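\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\spec}{spec}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The exact width of the metastable packet]{The exact width of the metastable packet\\ in the Fermi--Pasta--Ulam system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Metastability, dispersive shock waves, soliton gas, Fermi--Pasta--Ulam model}

\begin{abstract}
We prove the $\epsilon^{1/4}$ law for the width of the FPU packet, with its exact prefactor, in a regime where dispersive shocks develop. When the first mode is excited, the mean square frequency of the spectrum, averaged over many shock times, is asymptotic to $c_*|\alpha|\sqrt\epsilon$. The universal constant $c_*$ is the value of an explicit variational problem, and $5.56<c_*<5.98$. The packet forms in a time of exact order $N\epsilon^{-1/2}$. For non integrable chains this holds for $\epsilon^{-1/4-\delta}\le N\le\epsilon^{-1/2+\delta}$. For the Toda chain there is no upper bound on $N$.
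\end{abstract}

\maketitle

\section{Introduction}

Fermi, Pasta and Ulam (FPU) gave all the energy of an anharmonic chain to its longest wave, and found that only a few other modes received a share~\cite{FPU}. Two lines of research grew from that experiment, and this paper needs both.

The first concerns integrable equations. Zabusky and Kruskal~\cite{ZK} passed to the KdV equation and saw a cosine steepen and break into solitons. The oscillations which replace the shock were described by Gurevich and Pitaevskii~\cite{GP}. The small dispersion limit was studied by Lax and Levermore~\cite{LL} and, for periodic data, by Venakides~\cite{Ve}. When very many solitons overlap one speaks of a soliton gas. El~\cite{El} derived an integral equation for their velocities, the \emph{equation of state}, and Kuijlaars and Tovbis~\cite{KT} studied it variationally. Rigorous microscopic results of this kind are recent and concern other data: KdV gases away from condensation~\cite{Do}, and Toda lattices with independent random entries~\cite{AN}.

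The second line comes from statistical mechanics. Simulations show a long lived packet of modes, with frequencies up to $\omega\sim\epsilon^{1/4}$, where $\epsilon$ is the specific energy~\cite{BGG}. Heuristic derivations of this law are given in~\cite{Sh,PB}. Lorenzoni and Paleari~\cite{LP} found numerically that the packet is made of dispersive shock waves. By rescaling KdV they obtained
\begin{equation}\label{laws}
\omega\sim\epsilon^{1/4},\qquad t\lesssim N\epsilon^{-1/2}+\epsilon^{-3/4}
\end{equation}
for its width and its time of formation, $N$ being the number of particles. Their rescaled problem still contains a parameter, the length $N\epsilon^{1/4}$ of the chain, and the argument assumes that the outcome does not depend on it. The spectrum at the shock time was later analysed in~\cite{GMPR}.

The existence of the packet was proved in~\cite{BP,BM} for bounded $N\epsilon^{1/4}$, where dispersion is not small. The recent theorems on the KdV limit~\cite{KL,HJ} also concern data of bounded size in the KdV scaling. In~\cite{BP2} the energy is confined below a small fixed wave number, provided the total energy is small. We refer to~\cite{BCM} for a survey. To our knowledge, no earlier theorem gives the width of the packet when $N\epsilon^{1/4}\to\infty$, and its prefactor has not been determined.

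\medskip
Here we replace the first law in \eqref{laws} by an asymptotic equality, and the second by a two sided estimate. The mechanism is the following. After many shock times the dispersive shocks have merged into a soliton gas. The width of the packet is not a conserved quantity, but it is determined by the \emph{current} of one, and the equation of state fixes that current.

After stating the result, we control the chain through its Lax matrix (Sect.~\ref{s.ms}) and compute the current of a stationary soliton gas (Sect.~\ref{s.gas}). The two parts are joined in Sect.~\ref{s.fpu}.

\subsection{The model}
We consider the chain with fixed ends, $x_0=x_{N+1}=0$, and Hamiltonian
\[
H=\sum_{j=1}^N\frac{y_j^2}2+\sum_{j=0}^NV(x_{j+1}-x_j),\qquad V(s)=\frac{s^2}2+\frac\alpha3s^3+O(s^4),\quad\alpha\ne0,
\]
with $V$ smooth. This covers the $\alpha$--model, the $\alpha,\beta$--model, and the Toda chain $V(s)=(e^{2\alpha s}-1-2\alpha s)/(4\alpha^2)$. The harmonic energies are
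\[
E_k=\tfrac12(\hat y_k^2+\omega_k^2\hat x_k^2),\qquad \omega_k=2\sin\frac{k\pi}{2(N+1)},\qquad \hat x_k=\sqrt{\tfrac2{N+1}}\sum_jx_j\sin\frac{jk\pi}{N+1}.
\]
The initial datum is that of~\cite{FPU}: $x_j(0)$ is proportional to $\sin\frac{j\pi}{N+1}$, and $y_j(0)=0$. We put
\[
E=E_1(0),\qquad \epsilon=\frac E{N+1},\qquad \Omega^2(t)=\frac1E\sum_k\omega_k^2E_k(t),\qquad t_*=\frac{N+1}{\pi|\alpha|\sqrt\epsilon}.
\]
Thus $\Omega$ is the width of the packet, and $t_*$ is the shock time of the dispersionless limit.

To define the constant, we use on $-1\le\lambda\le1$ also the coordinate $\eta=\sqrt{1-\lambda}$, and set
\[
\gamma(\lambda)=\frac1{2\pi}\int_0^{2\pi}(\cos\theta-\lambda)_+^{1/2}d\theta,\qquad \cN(\lambda)=\frac{\gamma(-\lambda)}\pi,\qquad f_0=d\cN .
\]
For a measure $\nu$ on $(0,\sqrt2]$ and $\Re\kappa>0$, let
\[
\Gamma\nu(\kappa)=\int\log\Big|\frac{\kappa+\eta}{\kappa-\eta}\Big|\,\nu(d\eta).
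\]
This is the Green potential of the half plane. Hence the form
\[
B(\varphi,\psi)=\int\big(\gamma\varphi+\Gamma(\varphi f_0)\big)\psi\,df_0
\]
is symmetric and positive on bounded functions. We define
\begin{equation}\label{cstar}
Y=\sup_\varphi\frac{\big(\int\eta^3\varphi\,df_0\big)^2}{B(\varphi,\varphi)},\qquad c_*=80-\frac{512}3\,Y .
\end{equation}

\begin{theorem}\label{main}
Fix $V$ and $\delta>0$. Consider any sequence of triples $(\epsilon,N,T)$ with
\begin{equation}\label{regime}
\epsilon\to0,\qquad N\ge\epsilon^{-1/4-\delta},\qquad T/t_*\to\infty,\qquad T\le\frac1{\epsilon|\log\epsilon|}.
\end{equation}
For the Toda chain the last condition is not required. Then the following hold.
\begin{enumerate}
\item[(a)] \emph{Width.} One has $5.56<c_*<5.98$, and
\[
\frac1T\int_0^T\Omega^2(t)\,dt=\big(c_*+o(1)\big)\,|\alpha|\sqrt\epsilon .
\]
\item[(b)] \emph{Formation.} Uniformly for $0\le t\le T$,
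\[
\Omega^2(t)\le\big(C\min\{1,\sqrt{t/t_*}\}+o(1)\big)|\alpha|\sqrt\epsilon .
\]
The first time at which $\Omega^2$ reaches $\frac12c_*|\alpha|\sqrt\epsilon$ is of exact order $t_*$.
\item[(c)] \emph{Spectrum.} Place the mass $\frac1{TE}\int_0^TE_k\,dt$ at the point $\omega_k/(\alpha^2\epsilon)^{1/4}$. These measures are tight. Every limit $\nu$ is a probability measure with $\int x^2d\nu=c_*$, and $\int e^{\theta x}d\nu\le C_\theta$ for all $\theta<1/\sqrt2$. In particular, a fixed fraction of the energy lies at frequencies between $(\alpha^2\epsilon)^{1/4}$ and $C(\alpha^2\epsilon)^{1/4}$.
\end{enumerate}
\end{theorem}

{\sl Remark:} The root mean square frequency is eventually between $2.35$ and $2.45$ times $(\alpha^2\epsilon)^{1/4}$, whatever $N$ and the quartic coefficient are. For the Toda chain one may take the thermodynamic limit $N\to\infty$ first and then let $\epsilon\to0$.

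{\sl Remark:} For a non integrable chain, \eqref{regime} forces $N=o(\epsilon^{-1/2}/|\log\epsilon|)$. We therefore reach neither the thermodynamic limit nor the exponentially long times discussed in~\cite{LP}. We also do not prove that the measure $\nu$ is unique, or that it has no atom at zero.

\section{Metastability and the Lax matrix}\label{s.ms}

Extend $x_j$ to an odd sequence of period $n=2(N+1)$, and put
\[
r_j=2\alpha(x_{j+1}-x_j),\qquad p_j=2\alpha y_j,\qquad \mu=2(\alpha^2\epsilon)^{1/4}.
\]
We write $\av\cdot$ for the average over a period, and $\nabla r_j=r_{j+1}-r_j$. The equations of motion are
\[
\dot r_j=p_{j+1}-p_j,\qquad\dot p_j=F(r_j)-F(r_{j-1}),\qquad F(r)=e^r-1+\phi(r),
\]
where $\phi=O(r^3)$ and $\phi'=O(r^2)$. The Toda case is $\phi=0$. Initially $p=0$ and $r_j=\pm\mu^2\cos(2\pi(j+\frac12)/n)$. At all times
\begin{equation}\label{sym}
\av r=\av p=0,\qquad r_{-j}=r_{j-1},\qquad p_{-j}=-p_j .
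\end{equation}
In these variables
\begin{equation}\label{Om}
\Omega^2=4\mu^{-4}D,\qquad D=\tfrac12\av{(\nabla r)^2+(\nabla p)^2},\qquad t_*=\frac{2n}{\pi\mu^2}.
\end{equation}
By \eqref{regime}, $n\mu\ge c\mu^{-4\delta}$ and $n=o(\mu^2T)$. If $\phi\neq0$ we also have $\mu^4T\to0$ and $n\mu^2\log n\to0$.

\begin{proposition}\label{apriori}
For small $\epsilon$, and uniformly for $|t|\le2T$,
\[
\max_j(|r_j|,|p_j|)\le M_0\mu^2,\qquad D=\av{r^3+3rp^2}+o(\mu^6),
\]
where $M_0$ is an absolute constant. In particular $D\le C\mu^6$.
\end{proposition}

We compare the chain with the Toda lattice, following an established practice~\cite{BM}. With $a_j=e^{r_j/2}$, define on $\ell^2(\mathbb Z)$
\[
(L\psi)_j=a_j\psi_{j+1}+a_{j-1}\psi_{j-1}-p_j\psi_j,\qquad (P\psi)_j=\tfrac12(a_{j-1}\psi_{j-1}-a_j\psi_{j+1}).
\]
Then
\begin{equation}\label{lax}
\dot L=[P,L]-h,\qquad h_j=\phi(r_j)-\phi(r_{j-1}),
\end{equation}
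where $h$ acts diagonally. Let $R=(z-L)^{-1}$ and $G_j=R_{jj}$.

\begin{lemma}\label{res}
Suppose that $|r_j|,|p_j|,|z-2|\le M\mu^2$, and that $d=\mu^{-2}\operatorname{dist}(z,\spec L)>0$. Then $\psi=R\delta_j$ satisfies
\[
\|\nabla\psi\|_2+\mu\|\psi\|_2\le C_M\,\mu^{-1/2}d^{-1}.
\]
The bound on $\|\psi\|_2$ also holds near $z=-2$.
\end{lemma}

\begin{proof}
Take $z_0=2+C_M\mu^2$ with $C_M$ large. The quadratic form of $z_0-L$ is then equivalent to $\|\psi\|_*^2=\|\nabla\psi\|_2^2+\mu^2\|\psi\|_2^2$. The vector $\psi^0=(z_0-L)^{-1}\delta_j$ obeys $c\|\psi^0\|_*^2\le\psi^0_j\le C\mu^{-1/2}\|\psi^0\|_*$. The operator $(z_0-L)R$ maps $\psi^0$ to $\psi$, commutes with $L$, and has norm at most $C/d$. This proves the bound. Conjugation by $(-1)^j$, together with $p\to-p$, exchanges the two edges.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{apriori}]
We assume the first bound with $2M_0$ on a time interval, and recover it with $M_0$. Under this assumption $|h_j|\le C\mu^6$ and $\av{h^2}\le C\mu^8D$. In the Toda case $h=0$, so the quantities $I$ and $\cR$ below are constant and no restriction on time is needed.

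\emph{Step 1: the gradient.} Put $c_j=e^{r_j}-1$. Consider the Toda integral
\begin{align*}
I&=\av{3(L^2)_{jj}-\tfrac14(L^4)_{jj}}-\tfrac92\\
&=\big\langle\tfrac12(\nabla p)^2+\tfrac12(\nabla c)^2+3c-\tfrac32c^2-c_j(p_j^2+p_jp_{j+1}+p_{j+1}^2)-\tfrac14p^4\big\rangle .
\end{align*}
Since $\av{\log(1+c)}=0$, we have $\av{3c-\frac32c^2}=-\av{r^3}+O(\mu^8)$. Therefore
\[
I=D-\av{r^3+3rp^2}+O(\mu D+\mu^7).
\]
Only $h$ contributes to $\dot I$, so
\[
|\dot I|\le C(D^{1/2}+\mu^4)\av{h^2}^{1/2}\le C\mu^4(|I|+\mu^6).
\]
Also $I(0)=O(\mu^4n^{-2}+\mu^7)=o(\mu^6)$. Gronwall's lemma gives $I=o(\mu^6)$. This is the second claim, and it implies $\av{h^2}\le C\mu^{14}$.

\emph{Step 2: a positive sum rule.} Let $k$ be the density of states of $L$, and $W(z)=\int\log(z-\lambda)\,k(d\lambda)$. As $\av r=0$, $\Re W$ is the Lyapunov exponent. It is also the Green function of the complement of $\spec L$, with pole at infinity. Put
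\[
A(z)=\sqrt{z^2-4}\,\Big(W(z)-\log\frac{z+\sqrt{z^2-4}}2\Big).
\]
On $(-2,2)$ one has $\Im A(\lambda+i0)=\sqrt{4-\lambda^2}\,\Re W$. For $|\lambda|>2$, it equals $\pi\sqrt{\lambda^2-4}$ times the mass of $k$ beyond $\lambda$. At infinity $A\sim-H_T/z$, where $H_T=\av{p^2/2+e^r-1}$. Hence
\[
A(z)=\int\frac{\sigma(d\lambda)}{\lambda-z},\qquad \sigma\ge0,\qquad\sigma(\mathbb R)=H_T .
\]
This is the periodic form of a sum rule of Killip and Simon~\cite{KS}.

Let $\chi(\lambda)=\chi_0((|\lambda|-2)/\mu^2)$, where $0\le\chi_0\le1$ is smooth, equals $1$ on $[-3,3]$, and is supported in $[-4,4]$. The quantity
\[
\cR=\int(1-\chi)\,d\sigma\ge0
\]
is a Toda integral. It measures the energy carried away from the two spectral edges.

\emph{Step 3: $\cR$ at time zero.} Initially $\spec L\subset[-2-2\mu^2,2+2\mu^2]$, so only $|\lambda|\le2-3\mu^2$ contributes. The transfer matrix at site $j$ is
\[
\frac1a\begin{pmatrix}\lambda&-1\\a^2&0\end{pmatrix},\qquad a=a(x)=e^{\pm\frac12\mu^2\cos(2\pi x+\pi/n)},\quad x=\frac jn .
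\]
Write $\lambda/a=2\cos\theta(x)$. Then $\sin\theta\ge c\mu$, and every derivative of $\theta$ is $O(\sin\theta)$. Conjugate by the affine map which sends $i$ to the fixed point $e^{i\theta}/a$. The cocycle becomes a rotation by $\theta(x)$ times $1+O(\beta)$, with $\beta=1/n$, in every $C^l$ norm.

A matrix of this form has a fixed point within $O(\beta/\mu)$ of $i$. A further conjugation therefore replaces $\beta$ by $\beta/(n\mu)$, and changes $\theta$ by $O(\beta)$. After $m$ steps we get $\Re W(\lambda)\le C_mn^{-1}(n\mu)^{-m}$. Taking $m$ large gives
\[
n\log n\;\cR(0)=o(\mu^4).
\]

\emph{Step 4: the drift of $\cR$.} Let $\cR_s$ be the value of $\cR$ at $(r,p+sh)$, so that $\dot\cR=\partial_s\cR_s|_{s=0}$. For $|s|\le\mu^{-4}$ this state is still $O(\mu^2)$. Near $\pm2$, Lemma~\ref{res} and Schur's test give
\[
|\partial_s^2W|=\Big|\Big\langle h_j\sum_iR_{ji}^2h_i\Big\rangle\Big|\le C\av{h^2}\mu^{-3}d^{-2}.
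\]
By the Cauchy--Pompeiu formula, $\int\chi\,d\sigma$ is a constant times the area integral of $A\,\bar\partial\tilde\chi$, where $\tilde\chi$ is an almost analytic extension of $\chi$. We choose it supported within $C\mu^2$ of $\pm2$, with $|\bar\partial\tilde\chi|\le C\mu^{-2}(\Im z/\mu^2)^2$. On this set $|\sqrt{z^2-4}|\le C\mu$. Since $\partial_s^2H_T=\av{h^2}$, it follows that $|\partial_s^2\cR_s|\le C\av{h^2}\le C\mu^{14}$.

Now use Taylor's formula and the inequality $\cR_s\ge0$ at $s=\pm\mu^{-4}$. We obtain
\[
|\dot\cR|\le\mu^4\cR+C\mu^{10}.
\]
Thus $\cR\le C\cR(0)+C\mu^{10}T$, and $n\log n\;\cR=o(\mu^4)$ throughout the interval.

\emph{Step 5: the gaps.} By \eqref{lax}, the spectrum moves by at most $C\mu^6T=o(\mu^2)$. Its extreme points thus stay within $3\mu^2$ of $\pm2$.

Let $(\lambda_1,\lambda_2)$ be the part of the $i$th gap lying in $|\lambda|\le2-4\mu^2$, and let $l_i$ be its length. The polynomial $1+(\lambda-\lambda_1)(\lambda_2-\lambda)/18$ is bounded by one in modulus on the spectrum. The Bernstein--Walsh inequality gives
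\[
\Re W\ge c\sqrt{(\lambda-\lambda_1)(\lambda_2-\lambda)}\quad\text{on }(\lambda_1,\lambda_2).
\]
By min--max, this gap lies within $C\mu^2$ of $2\cos(\pi i/n)$. As also $\sqrt{4-\lambda^2}\ge\mu$ on $(\lambda_1,\lambda_2)$, we have $\sqrt{4-\lambda^2}\ge c\sin(\pi i/n)$ there. Hence $\cR\ge c\sum l_i^2\sin(\pi i/n)$, and
\[
\sum l_i\le C(n\log n\;\cR)^{1/2}=o(\mu^2).
\]
The total length of all the gaps is therefore at most $15\mu^2$.

\emph{Step 6: the pointwise bound.} The classical product formula~\cite{Te} reads
\[
G_j(z)=\prod_i(z-\xi_i)\Big/\prod_l(z-\lambda_l)^{1/2},
\]
where the $\lambda_l$ are the band edges and $\xi_i$ lies in the closure of the $i$th gap. On the other hand,
\[
\log(zG_j)=-\frac{p_j}z+\frac{p_j^2/2+a_j^2+a_{j-1}^2}{z^2}+O(z^{-3}).
\]
Comparing the two, Step 5 gives $|p_j|+|a_j^2+a_{j-1}^2-2|\le C_0\mu^2$ with an absolute constant.

The same bound holds along the whole Toda orbit through the present state, since that orbit is isospectral. On it $\ddot p_j=a_j^2\nabla p_j-a_{j-1}^2\nabla p_{j-1}$ is $O(\mu^2)$. By Landau's inequality, so is $\dot p_j=a_j^2-a_{j-1}^2$, again with an absolute constant. This bounds $r_j$, fixes $M_0$, and closes the argument.
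\end{proof}

\section{The gas of solitons}\label{s.gas}

This section concerns the KdV equation
\begin{equation}\label{kdv}
u_\tau=6uu_X-u_{XXX}
\end{equation}
and the operator $-\partial_X^2+u$, at the spectral parameter $\zeta=-\kappa^2$. We denote its diagonal Green function by $g=g(X,\kappa)$.

Let $\cM$ be the class of potentials whose spectrum lies in $[-2,\infty)$ and which are reflectionless on $(0,\infty)$. We use two results of Lundina and Marchenko (see~\cite{Ma} and~\cite[Sect.~4]{HMR}). First, $\cM$ is compact for locally uniform convergence, and
\begin{equation}\label{der}
|\partial_X^lu|\le2^{2+l/2}(l+1)!\qquad(l\ge0,\ u\in\cM).
\end{equation}
Second, let $\psi_\pm$ be the solutions which decay at $\pm\infty$. Then $m_\pm=\partial_X\psi_\pm/\psi_\pm$ differs from $\mp\kappa$ by the Cauchy transform of a measure on $[-\sqrt2,\sqrt2]$ of mass at most $2$.

For $u\in\cM$, $g$ is purely imaginary on $\zeta>0$. Its exponential Herglotz representation shows that $2\kappa g$ is a Herglotz function of $\zeta$, analytic outside $[-2,0]$. It has no atom at $0$, because $|g|\le C/|\Im\zeta|$. Therefore
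\begin{equation}\label{grep}
2\kappa g=1+\int\frac{2\eta\,\varrho(d\eta)}{\kappa^2-\eta^2},
\end{equation}
where $\varrho$ is the spectral measure of $g$ on $[-2,0)$, written in the variable $\eta=\sqrt{-\zeta}$. Its mass is uniformly bounded. The standard expansion of $g$ at infinity gives
\begin{equation}\label{mom}
\begin{gathered}
\int\eta\,d\varrho=-\frac u4,\qquad\int\eta^3d\varrho=\frac{3u^2-u_{XX}}{16},\\
\int\eta^5d\varrho=-\frac{10u^3-10uu_{XX}-5u_X^2+u_{XXXX}}{64}.
\end{gathered}
\end{equation}
Along \eqref{kdv}, $g$ is a conserved density (see e.g.~\cite{KV}):
\[
g_\tau+(q-2g_{XX})_X=0,\qquad q=(6u+12\kappa^2)g .
\]
By \eqref{grep} and \eqref{mom},
\begin{equation}\label{qrep}
2\kappa q=12\kappa^2+\int\frac{2\eta\,(6u+12\eta^2)\,\varrho(d\eta)}{\kappa^2-\eta^2}.
\end{equation}

We call \emph{soliton gas} a random solution of \eqref{kdv} on $\mathbb R^2$, with $u(\cdot,\tau)\in\cM$, whose law is invariant under translations of $(X,\tau)$. Ergodicity is not assumed. Set
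\[
w(\kappa)=\frac1{2\pi}\int_0^{2\pi}\sqrt{\kappa^2-1+\cos\theta}\;d\theta=\kappa-\frac1{2\kappa}-\frac3{16\kappa^3}-\frac5{32\kappa^5}-\cdots .
\]

\begin{proposition}\label{gas}
Suppose that a soliton gas satisfies, for all large real $\kappa$ and $\kappa'$,
\begin{gather}
\EE\,g(\kappa)=\frac1{2\kappa}\frac{dw}{d\kappa},\label{H1}\\
\Cov\big(q(\kappa),g(\kappa')\big)=\Cov\big(q(\kappa'),g(\kappa)\big).\label{H2}
\end{gather}
Then $\EE\,u_X^2=-2\,\EE(u+1)^3=c_*/8$.
\end{proposition}

Condition \eqref{H1} says that the density of states is that of the initial cosine. Condition \eqref{H2} will replace ergodicity.

Let $\cI$ be the $\sigma$--field of translation invariant events. The density of the solitons and their current are the random measures
\[
f=\EE[\varrho\,|\,\cI],\qquad v=\EE[(6u+12\eta^2)\varrho\,|\,\cI].
\]
Note that $|v|\le Cf$.

We shall use two consequences of the ergodic theorem. Let $a\,dX+b\,d\tau$ be a closed form with bounded stationary coefficients, and let $\Psi$ be a primitive. The functions $\Psi(\rho\,\cdot)/\rho$ are uniformly Lipschitz, and their gradients converge weakly as $\rho\to\infty$. So, almost surely,
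\begin{equation}\label{erg}
\Psi(X,\tau)=X\,\EE[a|\cI]+\tau\,\EE[b|\cI]+o(|X|+|\tau|).
\end{equation}
For two such forms, the weak continuity of Jacobians gives
\begin{equation}\label{jac}
\EE[a\tilde b-\tilde ab\,|\,\cI]=\EE[a|\cI]\,\EE[\tilde b|\cI]-\EE[\tilde a|\cI]\,\EE[b|\cI].
\end{equation}

The next lemma is El's equation of state. We derive it from the subharmonicity of Lyapunov exponents~\cite{CS}, applied in every direction of space--time. The resulting sign condition is of Lax--Levermore type.

\begin{lemma}\label{eos}
For every soliton gas, almost surely, $\Gamma f\le\Re\kappa$ and
\[
(\eta-\Gamma f)\,v=(4\eta^3-\Gamma v)\,f .
\]
\end{lemma}

\begin{proof}
Equation \eqref{kdv} is the compatibility condition of
\[
\psi_{XX}=(u+\kappa^2)\psi,\qquad\psi_\tau=(2u-4\kappa^2)\psi_X-u_X\psi .
\]
Let $\Phi(X,\tau,\kappa)$ be the fundamental matrix of this system for $(\psi,\psi_X)$, equal to the identity at the origin. It is entire in $\kappa$, has determinant one, and $0\le\log\|\Phi\|\le C(1+|X|+|\tau|)$ locally uniformly in $\kappa$.

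Let $\Re\kappa>0$ and $\kappa\notin(0,\sqrt2]$. The $\tau$--equation has bounded coefficients, so it preserves decay at $X=\pm\infty$. We may thus take $\psi_\pm$ to solve both equations, with $\psi_+(0,0)=1$ and Wronskian one. Then $\psi_+\psi_-=g$. Since $m_\pm$ and $g$ are bounded,
\begin{equation}\label{norm}
\log\|\Phi\|=\big|\log|\psi_+|\big|+O(1).
\end{equation}

The function $\log\psi_+$ is a primitive of $m_+dX+((2u-4\kappa^2)m_+-u_X)\,d\tau$. By \eqref{erg},
\[
\log\psi_+=-\Lambda+o(|X|+|\tau|),
\]
with $\Lambda$ linear in $(X,\tau)$. By Vitali's theorem this holds almost surely for all such $\kappa$, and it may be differentiated in $\kappa$. The expansion $m_+=-\kappa-u/(2\kappa)-u_X/(4\kappa^2)+O(\kappa^{-3})$ gives $\Lambda=X\kappa-4\tau\kappa^3+O(1/\kappa)$.

To compute $\Lambda$, consider the Wronskian
\[
Z=(\partial_\zeta\psi_+)\,\partial_X\psi_--(\partial_\zeta\partial_X\psi_+)\,\psi_-=\partial_\zeta\log\psi_+-g\,\partial_\zeta m_+ .
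\]
Differentiating the linear system in $\zeta$ gives $Z_X=g$ and
\[
Z_\tau=4\,\partial_X\psi_+\,\partial_X\psi_--(2u+8\kappa^2)g=2g_{XX}-q .
\]
Hence $\partial_\kappa\Lambda=2\kappa\,(X\EE[g|\cI]-\tau\EE[q|\cI])$. We integrate from infinity, using \eqref{grep} and \eqref{qrep}, and find
\begin{equation}\label{Lam}
\Lambda=X\kappa-4\tau\kappa^3-\int\log\frac{\kappa+\eta}{\kappa-\eta}\;(Xf-\tau v)(d\eta).
\end{equation}

For $(X,\tau)=(1,0)$ the decay of $\psi_+$ gives $\Re\Lambda\ge0$, that is, $\Gamma f\le\Re\kappa$. This extends to the segment by lower semicontinuity. Thus $\ell=\Re\Lambda$ is a difference of locally bounded superharmonic functions on $\Re\kappa>0$. It belongs to $H^1_{\rm loc}$, and $\Delta\ell=2\pi(Xf-\tau v)$.

By \eqref{norm}, $|\ell|$ is almost everywhere the limit of $\rho^{-1}\log\|\Phi(\rho X,\rho\tau,\cdot)\|$. These functions are subharmonic and locally uniformly bounded, so $\Delta|\ell|\ge0$ as a distribution. For every test function $\varphi\ge0$ we conclude that
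\[
2\pi\int\varphi\ell\;d(Xf-\tau v)=-\int\nabla\ell\cdot\nabla(\varphi\ell)=-\int\nabla|\ell|\cdot\nabla(\varphi|\ell|)\ge0 .
\]
The first equality follows by radial mollification of $\varphi\ell$, which converges both in $H^1$ and boundedly at every point.

Write $v=sf$. We have shown that, $f$--almost everywhere and for all rational $X,\tau$,
\[
\big(X(\eta-\Gamma f)-\tau(4\eta^3-\Gamma v)\big)\,(X-\tau s)\ge0 .
\]
Letting $X/\tau$ tend to $s$ from both sides proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gas}]
By \eqref{H1} and \eqref{grep},
\[
w=\kappa-\int\log\frac{\kappa+\eta}{\kappa-\eta}\,\EE f(d\eta).
\]
The boundary value of $w$ at $\kappa=\eta+i0$ is $\gamma(\lambda)+i\pi\cN(\lambda)$, with $\lambda=1-\eta^2$. Therefore $\EE f=f_0$ and
\begin{equation}\label{f0}
\Gamma f_0=\eta-\gamma,\qquad\int\eta\,df_0=\frac14,\quad\int\eta^3df_0=\frac9{32},\quad\int\eta^5df_0=\frac{25}{64}.
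\end{equation}
Put $v_0=\EE v$. Then $v_0=s_0f_0$ with $s_0$ bounded.

Apply \eqref{jac} to the forms $g\,dX-(q-2g_{XX})\,d\tau$ at $\kappa$ and at $\kappa'$. The terms with $g_{XX}$ add up to $X$--derivatives and drop out. So \eqref{H2} remains true when $g$ and $q$ are replaced by their conditional expectations. By \eqref{grep}, \eqref{qrep} and the uniqueness of Cauchy transforms, this means that
\begin{equation}\label{wedge}
\EE[v\otimes f-f\otimes v]=v_0\otimes f_0-f_0\otimes v_0 .
\end{equation}

For bounded $\varphi$, Lemma~\ref{eos} reads
\[
\int\varphi\eta\,dv-4\int\varphi\eta^3df=\iint\varphi(\eta)\log\Big|\frac{\eta+\eta'}{\eta-\eta'}\Big|\;(v\otimes f-f\otimes v)(d\eta,d\eta').
\]
All these integrals converge absolutely, with deterministic bounds. We take expectations and use \eqref{wedge}. The pair $(f_0,v_0)$ then satisfies the same identity, which by \eqref{f0} is
\[
B(s_0,\varphi)=4\int\eta^3\varphi\,df_0 .
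\]
By the Cauchy--Schwarz inequality, the supremum in \eqref{cstar} is attained at $s_0$. Hence $\int\eta^3dv_0=4Y$.

It remains to express this in terms of $u$. From \eqref{mom} and \eqref{f0},
\begin{gather*}
\EE u=-1,\qquad\EE u^2=\tfrac32,\qquad\EE(u^3+\tfrac12u_X^2)=-\tfrac52,\\
\int\eta^3dv_0=-\tfrac34\EE u^3-\tfrac9{16}\EE u_X^2=\tfrac{15}8-\tfrac3{16}\EE u_X^2 .
\end{gather*}
Thus $\EE u_X^2=10-\frac{64}3Y=c_*/8$, and $\EE(u+1)^3=\EE u^3+\frac52=-\frac12\EE u_X^2$.
\end{proof}

\section{The gas of solitons in the FPU chain}\label{s.fpu}

We first show that the chain, observed at a random place and time, converges to a soliton gas. We then verify \eqref{H2}, prove the theorem, and evaluate the constant.

\subsection{The continuum limit}
Choose $(x_0,t_0)$ uniformly in $[0,n)\times[0,T]$. For $(X,\tau)\in\mathbb R^2$ put
\[
t=t_0+24\mu^{-3}\tau,\qquad j=\lfloor x_0+(t-t_0)+X/\mu\rfloor,
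\]
and define
\[
U(X,\tau)=-\frac{r_j-p_j}{\mu^2}-1,\qquad U^-(X,\tau)=-\frac{r_j+p_j}{\mu^2}+1 .
\]
The frame follows the right moving wave $U$. By Proposition~\ref{apriori} both fields are bounded on compact sets. Their increments over a distance $l$ in $X$ have mean square at most $C(l+\mu)^2$.

Let $\vartheta(X,\tau)$ be a test function. Let $\theta(x,t)$ be the same function in the lattice variables, and set $\mathsf d\theta(x)=\theta(x+\frac12)-\theta(x-\frac12)$. Summation by parts gives
\begin{multline*}
\frac d{dt}\sum_j\big[r_j\theta(j+\tfrac12)-p_j\theta(j)\big]
=\sum_j\big[r_j(\theta_t+\mathsf d\theta)(j+\tfrac12)-p_j(\theta_t+\mathsf d\theta)(j)\big]\\
+\sum_j(F(r_j)-r_j)\,\mathsf d\theta(j+\tfrac12).
\end{multline*}
Here $\theta_t+\mathsf d\theta=\mu^3(\vartheta_\tau+\vartheta_{XXX})/24+O(\mu^5)$, and $F(r)-r=\mu^4(U+U^-)^2/8+O(\mu^6)$. Therefore
\begin{equation}\label{weak}
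\iint\big[U(\vartheta_\tau+\vartheta_{XXX})-3(U+U^-)^2\vartheta_X\big]\,dX\,d\tau=O(\mu).
\end{equation}

The same computation for $r+p$ gives $\iint U^-\vartheta_X=O(\mu)$. We also test the local conservation of energy,
\[
\frac d{dt}\Big(\frac{p_j^2}2+\int_0^{r_j}F\Big)=p_{j+1}F(r_j)-p_jF(r_{j-1}).
\]
Its flux in the moving frame is $-\frac12(r_j+p_j)^2+O(\mu^2|\nabla p_j|+\mu^6)$. So $\iint(U^--1)^2\vartheta_X\to0$ in mean.

The bound on the increments and \eqref{weak} make the laws of $U$ tight in $L^2_{\rm loc}(\mathbb R^2)$. We pass to a subsequence and use Skorokhod's representation. Then, almost surely, $U\to u$ in $L^2_{\rm loc}$, while $U^-$ and $(U^-)^2$ converge weakly$^*$ to functions of $\tau$ alone. Call $b(\tau)$ the limit of $U^-$. The law of $(u,b)$ is translation invariant, because $\mu^3T\to\infty$. By \eqref{weak},
\begin{equation}\label{drift}
u_\tau=6(u+b)u_X-u_{XXX}
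\end{equation}
in the sense of distributions.

From now on $z=2+\mu^2(\kappa^2-1)$, with $\kappa$ large, real and fixed. By Lemma~\ref{res} and the equation for $\psi=R\delta_j$, the sequences $\mu\psi$ and $\nabla\psi$ are bounded. As functions of $X$ they are equicontinuous on each side of the source. If $U(\cdot,\tau)\to u(\cdot,\tau)$, every limit of $\mu\psi$ is the $L^2$ solution of $(-\partial_X^2+u+\kappa^2)\psi=\delta$. Consequently
\begin{equation}\label{conv}
\mu G_j\to g,\qquad\nabla G_j\to g_X,
\end{equation}
boundedly and in $L^2_{\rm loc}(\mathbb R^2)$. Also $G_j\ge c/\mu$, since the form of $z-L$ is at most $C\|\cdot\|_*^2$.

Equation \eqref{lax} gives the balance law
\begin{equation}\label{bal}
\dot G_j+K_j-K_{j-1}=S_j,\qquad K_j=a_jR_{j,j+1},\qquad S_j=\sum_i\phi(r_i)\nabla(\psi^2)_i .
\end{equation}
By Lemma~\ref{res}, $|S_j|\le C\mu^4$; in the Toda case $S=0$. So $\mu\av G$ changes by $o(1)$ over the whole time interval. At $t=0$ the local limits of $U$ are the constants $\cos\theta-1$, with $\theta$ uniform. This proves \eqref{H1}.

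By \eqref{H1}, the mean density of states of the stationary potential $u(\cdot,\tau)$ is supported in $[-2,\infty)$. Its mean Lyapunov exponent is $\Re w$~\cite{JM}, which vanishes for $\zeta>0$. Both properties pass to almost every $X$--ergodic component, by positivity. Kotani's theorem~\cite{Ko} states that a bounded ergodic potential is almost surely reflectionless on any set where its Lyapunov exponent vanishes. Hence $u(\cdot,\tau)\in\cM$ for almost every $\tau$. By \eqref{der} and \eqref{drift}, $u$ is Lipschitz in $\tau$, and this holds for every $\tau$.

Finally, $u(X-6\int_0^\tau b,\tau)$ solves \eqref{kdv}. Given $b$, the law of $u$ is invariant under translations in $X$. This random shift therefore preserves both stationarity and the law at a fixed time. We have obtained a soliton gas which has the same law as $u$ at each time.

\subsection{The conservation laws}
Condition \eqref{H2} comes from the periodicity of the chain, through a discrete form of the div--curl lemma of Murat and Tartar~\cite{Ta}. Write $\bar\rho_j=(\rho_j+\rho_{j+1})/2$ and $\cov(\rho,J)=\av{\rho J}-\av\rho\av J$.

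\begin{lemma}\label{dc}
Suppose that $\dot\rho_j+J_j-J_{j-1}=S_j$, and likewise with tildes, all sequences having period $n$. Then, in supremum norms,
\[
\Big|\frac1T\int_0^T\big[\cov(\tilde J,\bar\rho)-\cov(J,\bar{\tilde\rho})\big]dt\Big|\le Cn\Big(\frac{\|\rho\|\|\tilde\rho\|}T+\|S\|\|\tilde\rho\|+\|\tilde S\|\|\rho\|\Big).
\]
\end{lemma}

\begin{proof}
Let $\Psi$ have mean zero and satisfy $\Psi_j-\Psi_{j-1}=\rho_j-\av\rho$. Then $|\Psi|\le2n\|\rho\|$ and $\dot\Psi=\av J-J+O(n\|S\|)$. Summing by parts, we see that $\frac d{dt}\av{\bar{\tilde\rho}\,\Psi}$ equals the integrand, up to the two source terms.
\end{proof}

The product form of the Green function gives $K_j(K_j+1)=a_j^2G_jG_{j+1}$, with $K_j>0$. So the flux in the moving frame is
\[
Q_j:=K_j+\tfrac12-\bar G_j=\frac{\frac14+(a_j^2-1)\bar G_j^2-\frac14a_j^2(\nabla G_j)^2}{K_j+\frac12+\bar G_j}=O(\mu).
\]
We use \eqref{conv} and the identity $1-g_X^2=4(u+\kappa^2)g^2-2gg_{XX}$. They give the weak$^*$ limit
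\begin{equation}\label{Qlim}
\frac{24\,Q}\mu\rightharpoonup\frac{3(1-g_X^2)}g-6(u+b)g=q-6g_{XX}-6bg .
\end{equation}
Below, expectations involving $b$ include an average over $0\le\tau\le1$.

Apply Lemma~\ref{dc} first to \eqref{bal} and to $\tilde\rho=r+p$, whose flux is $\tilde J_j=-p_{j+1}-F(r_j)$. The integrand is $-2\av{\bar G\,\bar{\tilde\rho}}+O(\mu^2)$. The right hand side is $O(n\mu/T+n\mu^2\|S\|)=o(\mu)$. Hence
\begin{equation}\label{bg}
\EE[bg]=\EE g .
\end{equation}

Apply it next to \eqref{bal} at $\kappa$ and at $\kappa'$. By antisymmetry, $K$ may be replaced by $Q$ in the integrand. The right hand side is $O(n\mu^{-2}/T+n\mu^{-1}\|S\|)=o(1)$; this is where $T\gg t_*$ is essential. Since $\mu\av G\to\EE g$ uniformly in time, the averaged spatial covariances converge to covariances of the limit law. So \eqref{H2} holds with $q-6g_{XX}-6bg$ in place of $q$. The terms with $g_{XX}$ cancel by stationarity in $X$, and those with $b$ cancel by \eqref{bg}. This proves \eqref{H2}.

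\subsection{The width and the time of formation}
We can now prove Theorem~\ref{main}, apart from the numerical bounds.

(a) One has $r^3+3rp^2=\frac12[(r-p)^3+(r+p)^3]$. By \eqref{sym} and the bound on $D$, the two cubes have the same average up to $O(\mu^7)$. Propositions~\ref{apriori} and~\ref{gas} then give
\[
\frac1{\mu^6T}\int_0^TD\,dt\longrightarrow-\EE(u+1)^3=\frac{c_*}{16}.
\]
The limit does not depend on the subsequence. The claim follows from \eqref{Om} and $\mu^2=4|\alpha|\sqrt\epsilon$.

(b) Let $\Pi$ be the projection on the wave numbers $\pm2\pi/n$. Since $F(r)-r=O(\mu^4)$, we have
\[
\Big|\frac d{dt}\av{(\Pi r)^2+(\Pi p)^2}\Big|\le\frac{C\mu^6}n .
\]
Conservation of energy gives $\av{r^2+p^2}=\mu^4/2+O(\mu^6)$. Hence $(1-\Pi)(r,p)$ has mean square at most $C\mu^4(t/t_*+\mu^2)$. The cubic average $\av{r^3+3rp^2}$ vanishes on the range of $\Pi$. Proposition~\ref{apriori} now gives the stated inequality.

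Let $t_1$ be the first time at which $\Omega^2$ reaches $\frac12c_*|\alpha|\sqrt\epsilon$. The inequality just proved gives $t_1\ge ct_*$. If $t_1/t_*$ were unbounded, (a) would fail along a subsequence with $\min(T,t_1)$ in place of $T$.

(c) Tightness follows from the bound on $\Omega^2$. By Parseval's identity,
\[
\frac1E\sum_kE_k\cos\frac{\pi kl}{N+1}=\frac2{\mu^4}\av{r_jr_{j+l}+p_jp_{j+l}} .
\]
Average in time, let $\mu l\to X$, and use \eqref{sym} again. We obtain
\[
\int\cos(xX/2)\,d\nu(x)=2\,\EE\big[(u(0)+1)(u(X)+1)\big].
\]
So $\nu$ is the normalized power spectrum of the gas. It has mass one, and for $l\ge1$
\[
\int x^{2l}d\nu=2\cdot4^l\,\EE(\partial_X^lu)^2 .
\]
For $l=1$ this equals $c_*$. By \eqref{der} it is at most $C\,8^l(l+1)!^2$, which gives the exponential moments. The last assertion follows from these bounds and $c_*>1$.

\subsection{The value of the constant}
We bound $Y$ on both sides with linear trial functions. Regard $w$ as a function of $\lambda=1-\kappa^2$, and denote $\lambda$--derivatives by primes. The vanishing of $\int_0^{2\pi}\partial_\theta[\sin\theta\,(\cos\theta-\lambda)^{-1/2}]\,d\theta$ gives
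\begin{equation}\label{ode}
4(1-\lambda^2)w''=w .
\end{equation}
So $\gamma$ and $\cN$ solve this equation on $(-1,1)$, and their Wronskian is constant. From $\gamma(1)=0$, $\gamma'(1)=-\sqrt2/4$ and $\cN(1)=2\sqrt2/\pi^2$ we get
\[
\gamma\cN'-\gamma'\cN=\pi^{-2}.
\]
The products $\gamma\cN$ and $\gamma'\cN'$ are even in $\lambda$. The function $w^2+\lambda=1/(8\lambda)+\cdots$ is the Cauchy transform of $2\gamma\cN\,d\lambda$, so that $\int\gamma\cN\,d\lambda=1/16$.

We shall identify potentials by their jumps. Let a function of $\kappa$ be odd, bounded, analytic off $[-\sqrt2,\sqrt2]$, real on the rest of the real axis, and zero at infinity. If its imaginary part at $\eta+i0$ is $-\pi\nu([-1,\lambda])$, then its real part is $\Gamma\nu$.

\smallskip
\noindent{\bf Lower bound on $Y$.} Apply this to $\kappa/2-\kappa^3/3-\lambda w/9+\frac49(1-\lambda^2)w'$. By \eqref{ode} the corresponding measure is $\lambda f_0$. Hence
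\[
\gamma\lambda+\Gamma(\lambda f_0)=\frac\eta2-\frac{\eta^3}3+\frac89\lambda\gamma+\frac49(1-\lambda^2)\gamma' .
\]
By parity, $\int\lambda(1-\lambda^2)\gamma'\cN'd\lambda=0$ and $\int\lambda^2\gamma\cN'd\lambda=1/(3\pi^2)$. With \eqref{f0} we find
\[
B(1,1)=\frac14,\qquad B(1,\lambda)=-\frac1{32},\qquad B(\lambda,\lambda)=\frac1{48}+\frac8{27\pi^2}.
\]
The functions $1$ and $\lambda+\frac18$ are $B$--orthogonal. Their integrals against $\eta^3f_0$ are $9/32$ and $-19/256$. Therefore
\[
Y\ge\frac{81}{256}+\Big(\frac{19}{256}\Big)^2\Big(\frac{13}{768}+\frac8{27\pi^2}\Big)^{-1}>0.43373 .
\]

\smallskip
\noindent{\bf Upper bound on $Y$.} If $\eta^3=\gamma\varphi+\Gamma\nu$ on $(0,\sqrt2]$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{dual}
Y\le\int\gamma\varphi^2df_0+\int\Gamma\nu\,d\nu .
\end{equation}
Take $\varphi=c+d\kappa^2$, and let $\varpi=d\kappa^3+(c-d/2)\kappa$ be the polynomial part of $\varphi w$. Then $\varpi-\varphi w$ corresponds to the measure $\nu_1=(\varphi\cN)'\,d\lambda$. So $\Gamma\nu_1=\varpi-\varphi\gamma$ on the segment, and the expansion at infinity gives
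\[
\int\eta\,d\nu_1=\frac c4+\frac{3d}{32},\qquad\int\eta^3d\nu_1=\frac{9c}{32}+\frac{15d}{64}.
\]
In terms of Chebyshev polynomials of $\eta/\sqrt2$, the remainder is
\[
\eta^3-\varpi=\sqrt2\,(\tfrac32-c-d)\,T_1+\tfrac1{\sqrt2}(1-d)\,T_3 .
\]
For odd $l$, $T_l$ is the potential of $l\,T_l\,d\eta/(\pi\sqrt{2-\eta^2})$. These measures are orthogonal for the energy, and have energy $l/4$. Let $\nu_2$ be the combination of them with potential $\eta^3-\varpi$, and take $\nu=\nu_1+\nu_2$. Note that
\[
\int\gamma\varphi^2df_0-\int\gamma\varphi\,d\nu_1=-\int\varphi\varphi'\gamma\cN\,d\lambda=\frac{d(c+d)}{16}.
\]
The right hand side of \eqref{dual} is therefore
\begin{multline*}
\frac{d(c+d)}{16}+\int(2\eta^3-\varpi)\,d\nu_1+\frac12\Big(\frac32-c-d\Big)^2+\frac38(1-d)^2\\
=\frac32-\frac{15}{16}c-\frac{57}{32}d+\frac{c^2}4+\frac{13}{16}cd+\frac34d^2 .
\end{multline*}
At $c=-21/46$, $d=33/23$ it equals $321/736$. Inserting the two bounds in \eqref{cstar}, we obtain
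\[
5.56<\frac{128}{23}\le c_*<5.98 .
\]
This completes the proof of Theorem~\ref{main}.

\end{document}
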